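\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\RCD}{\operatorname{RCD}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Singular spaces with positive scalar curvature]{Contracting maps from Alexandrov and RCD spaces with positive scalar curvature}
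\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that if a compact noncollapsed $\RCD(K,n)$ space, $n\geq3$, has positive scalar curvature almost everywhere, as measured by volumes of small balls, then every map from it to a compact locally $\CAT(0)$ space, or to a complete manifold of nonpositive curvature, can be deformed into a set of dimension at most $n-1$. For Alexandrov spaces this was conjectured by Gromov. We also prove that when the scalar curvature is at least $\sigma>0$, every $1$-Lipschitz map to a Euclidean space lies within $7(n+1)/\sqrt\sigma$ of a map whose image has zero $n$-dimensional measure. The proofs use conditional entropy and optimal transport in place of spinors and minimal hypersurfaces.
\end{abstract}
\maketitle

\section{Introduction}

Scalar curvature can be read off from the volumes of small balls, and so one may ask how much of its topological content survives on spaces that have distances and volumes but no smooth structure. For smooth manifolds a great deal is known. Positive scalar curvature obstructs maps of nonzero degree to tori and to nonpositively curved manifolds, by the minimal hypersurface method of Schoen -- Yau (\cite{SY}; see \cite{BZ} for all dimensions) and, in the spin case, by the Dirac operator method of Gromov -- Lawson \cite{GL}. Recent preprints of OpenAI prove that it forces rational inessentiality \cite{O1} and a bound on the Urysohn width \cite{O2}.

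Some of these obstructions extend to metrics that are smooth away from a small closed set (see, for instance, \cite{LM}, \cite{DWWW}, \cite{BZ}). The singular set of an Alexandrov space, however, can be dense, and the space need not be a manifold. Obstructions that use only volumes of balls, such as that of Guth \cite{Gu}, lose a dimensional constant, and therefore do not detect scalar curvature. Gromov proposed that the theory of positive scalar curvature should nevertheless extend to Alexandrov spaces \cite[Sections 1 and 7]{Gr1}; volumetric notions of scalar curvature on singular spaces have since been studied in \cite{De} and \cite{FHS}. In particular, he conjectured that if an $n$-dimensional Alexandrov space has positive scalar curvature at its regular points, then every map from it to a space with $\CAT(0)$ universal cover contracts to an $(n-1)$-dimensional subset.

We prove this conjecture for all compact targets and all complete Riemannian targets, and we need only a lower Ricci bound on the source. Recall that an $\RCD(K,n)$ space is \emph{noncollapsed} if its measure is the Hausdorff measure $m=\cH^n$ \cite{DPG}. Examples are $n$-dimensional Alexandrov spaces with curvature bounded below (\cite{Pet}, \cite{ZZ}) and noncollapsed Ricci limit spaces. On such a space, with $\omega_n$ the volume of the Euclidean unit ball, set
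\begin{equation*}
\Sc(x):=\liminf_{r\searrow0}\frac{6(n+2)}{r^2}\left(1-\frac{m(B(x,r))}{\omega_nr^n}\right)\in(-\infty,+\infty].
\end{equation*}
On a Riemannian manifold this is the scalar curvature. Our main result is:

\begin{theorem}\label{thm:main}
Let $X$ be a compact noncollapsed $\RCD(K,n)$ space, where $n\geq3$ and $K\in\R$. Suppose that $\Sc\geq0$ almost everywhere and that $\Sc>0$ on a set of positive measure. Let $Y$ be either
\begin{enumerate}
\item a compact length space whose universal cover is $\CAT(0)$, or
\item a complete Riemannian manifold of nonpositive sectional curvature.
\end{enumerate}
Then every continuous map $f:X\to Y$ is homotopic to a map that factors through a finite complex of dimension at most $n-1$, and whose image has Hausdorff dimension at most $n-1$.
\end{theorem}

The dimension of $Y$ is arbitrary, and $X$ is not assumed to be orientable, spin, or smooth anywhere. The conclusion rules out torsion and twisted homology classes as well as rational ones. We do not treat targets that are both noncompact and singular.

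\begin{question}
Does Theorem \ref{thm:main} hold for every aspherical complex $Y$ with torsion-free fundamental group?
\end{question}
\begin{question}
If $\Sc\geq0$ almost everywhere and the conclusion of Theorem \ref{thm:main} fails, then $\Sc=0$ almost everywhere. Must $X$ be flat?
\end{question}

The analytic input is a way of lowering the rank of a Lipschitz map by a bounded perturbation. Under a uniform lower bound it takes the following form.

\begin{theorem}\label{thm:width}
Let $X$ be a noncollapsed $\RCD(K,n)$ space, $n\geq 2$, with $\Sc\geq\sigma>0$ almost everywhere. Let $\Psi:X\to\R^N$ be $1$-Lipschitz, and let $Z\subset X$ be compact. Then there is a Lipschitz map $F:Z\to\R^N$ such that
\begin{equation*}
|F-\Psi|\leq\frac{7(n+1)}{\sqrt\sigma}\qquad\text{and}\qquad\cH^n(F(Z))=0.
\end{equation*}
\end{theorem}

\begin{remark}
The bound depends on neither $K$ nor $N$. It is optimal up to a universal factor, because for the inclusion of the unit sphere $S^n$ in $\R^{n+1}$ we have $\sigma=n(n-1)$, while any such $F$ must move some point by at least $1$.
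\end{remark}

\begin{remark}
An almost everywhere bound on $\Sc$ carries no information without some control on the remaining points. For example, the $2$-torus has metrics of curvature $1$ with a single cone point of angle greater than $2\pi$. The Ricci bound supplies this control through the Bishop -- Gromov inequality.
\end{remark}

Theorem \ref{thm:main} is deduced from a variant of Theorem \ref{thm:width} that applies to covering spaces. By a \emph{local isometry} we mean a map that sends a neighborhood of each point isometrically onto an open set.

\begin{theorem}\label{thm:cover}
Let $X$ be as in Theorem \ref{thm:main}. For every $\rho\in(0,1)$ there is $r=r(X,\rho)$ with the following property.

Suppose that $P:W\to X$ is a local isometry, that $Z\subset W$ is compact, and that $P$ preserves distances on $B(z,\rho)$ for all $z$ near $Z$. If $\Psi$ is a locally $1$-Lipschitz map from a neighborhood of $Z$ to $\R^N$, then there is a Lipschitz map $F:Z\to\R^N$ with $|F-\Psi|\leq r$ and $\cH^n(F(Z))=0$.
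\end{theorem}

The idea of the proof is to observe a random point of $X$ with noise. Positive scalar curvature makes the entropy of the point, given the observation, smaller than it would be in Euclidean space. This deficit survives if we also observe a suitable perturbation $F$ of $\Psi$ with arbitrarily high accuracy, and that is impossible if $F$ has rank $n$ on a set of positive measure.

Several ingredients have precedents. Our entropy is akin to Perelman's \cite{Per} and to the quantities in Bayesian Cram\'er -- Rao inequalities \cite{ALPC}, and the Fisher metric of the heat kernel was applied to scalar curvature by Ge \cite{Ge}. Replacing a metric by that of a graph while retaining a scalar curvature bound is the main device of \cite{O1}, where it is done by elliptic equations on smooth manifolds. Our use of the Brenier map follows the transport proofs of Barthe \cite{Ba} and Cordero-Erausquin \cite{CE}, and the tangent barrier is the one used for Gromov's $\mu$-bubbles \cite{Gr2}. The topological argument combines families of contracting maps, as in Connes -- Gromov -- Moscovici \cite{CGM} and \cite{O1}, with a transfer in the manner of Dold \cite{Do}.

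The paper is arranged as follows. Section \ref{sec:prelim} collects facts about RCD spaces and defines the entropy. In Section \ref{sec:step1} we derive the entropy deficit from the volumes of balls. In Section \ref{sec:step2} we use it to lower the rank of maps, and prove Theorems \ref{thm:width} and \ref{thm:cover}. Section \ref{sec:step3} contains the proof of Theorem \ref{thm:main}. A discretization lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncollapsed RCD spaces}
Let $X$ be a noncollapsed $\RCD(K,n)$ space, where we may take $K\leq0$. It is a proper geodesic space. We write $\lip u$ for the pointwise Lipschitz constant of $u$, and use the following known facts.

\begin{enumerate}
\item[(F1)] If $V_K(r)$ is the volume of an $r$-ball in the $n$-dimensional model space of Ricci curvature $K$, then $m(B(x,r))/V_K(r)$ is nonincreasing in $r$, is at most $1$, and tends to $1$ as $r\searrow0$ for almost every $x$ \cite{DPG}. In particular, $m(B(x,r))$ is comparable to $r^n$ for $r\leq1$ and $x$ in a compact set.

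\item[(F2)] A Poincar\'e inequality holds \cite{Ra}. Consequently \cite{HK}, a sequence of Lipschitz functions $u_j$, supported in a fixed compact set and with $\int u_j^2+(\lip u_j)^2$ bounded, subconverges in $L^2$. If $X$ is compact and $\int(\lip u_j)^2\to0$, the limit is constant.

\item[(F3)] For every $\eps>0$, almost all of $X$ is covered by countably many Borel sets that are $(1+\eps)$-bilipschitz to subsets of $\R^n$ (\cite{MN}, \cite{DPG}). In these charts Lipschitz maps are differentiable almost everywhere, the distance induces a measurable Riemannian metric $g_X$ with volume measure $m$, and the area formula holds \cite{Ki}.

\item[(F4)] There is $c_n>0$ such that, for almost every $x$ and all sufficiently small $\rho$, there is a continuous map $\iota$ from the closed unit ball of $\R^n$ to $B(x,\rho)$ with $d(\iota(u),\iota(u'))\geq c_n\rho$ whenever $|u-u'|\geq1$. This is a weak form of the Reifenberg theorem at regular points (\cite[Appendix 1]{CC}, \cite{KM}).
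\end{enumerate}

The product of $X$ with a flat torus $\mathbb T^k$ is a noncollapsed $\RCD(K,n+k)$ space, by tensorization \cite{EKS} and (F3). A small ball about $(x,z)$ has volume $\int_{|\zeta|<r}m(B(x,\sqrt{r^2-|\zeta|^2}))\,d\zeta$, so (F1) and Fatou's lemma give
\begin{equation}\label{eq:product}
\Sc_{X\times\mathbb T^k}(x,z)\geq\Sc_X(x).
\end{equation}

\begin{lemma}\label{lem:stable}
Let $F$ be a Lipschitz map from an open subset of $X$ to $\R^n$. For almost every $x$ at which $dF$ has rank $n$, there is $a>0$ such that the following holds for all small $\rho$: if $F'$ is continuous and $|F'-F|\leq a\rho$ on $B(x,\rho)$, then $F'(B(x,\rho))$ contains a ball of radius $a\rho$.
\end{lemma}
\begin{proof}
We may assume that (F4) holds at $x$, and that $x$ is a density point of a chart in which $F$ is differentiable at $x$. By (F1), every point of $B(x,\rho)$ is within $o(\rho)$ of the chart. Hence, for some $a'>0$,
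\[
|F(y)-F(z)|\geq a'd(y,z)-o(\rho)\qquad\text{for } y,z\in B(x,\rho).
\]
Let $a=a'c_n/4$ and $\phi=F'\circ\iota$. For small $\rho$ we get $|\phi(u)-\phi(-tu)|>a\rho$ whenever $|u|=1$ and $t\in[0,1]$. This is a homotopy on the unit sphere from $\phi-\phi(0)$ to an odd map, which has nonzero degree by Borsuk's theorem. So the image of $\phi$ contains $B(\phi(0),a\rho)$.
\end{proof}

\subsection{Channels and conditional entropy}
Let $Z$ be a compact subset of a space that admits a local isometry to $X$.

\begin{definition}
A \emph{channel} on $Z$ consists of a locally compact separable metric space $\Omega$ with a Radon measure $dp$, a continuous function $v:Z\times\Omega\to[0,\infty)$ with $\int v(x,p)\,dp=1$, and a Borel function $c$ from $\Omega$ to a compact subset of $(0,\infty)$, called the \emph{precision}. We require that
\begin{enumerate}
\item the law of $c$ under $v(x,p)\,dp$ does not depend on $x$, and
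\item the supremum and the Lipschitz constant of $v(\cdot,p)$ are at most $\bar v(p)$, where $\bar v(1+|\log\bar v|)$ is integrable.
\end{enumerate}
The channel is \emph{finite} if $\Omega$ is a finite set with counting measure; we then write $v_p(x)$ and $c_p$.
\end{definition}

We regard $p$ as a random output with law $v(x,p)\,dp$. Taking expectations in $p$, define
\[
\tau:=\E\,\frac1c,\qquad \kappa:=\frac12\,\E\log\frac{2\pi e}{c},\qquad G:=\E\Big[\frac1c\,d\log v\otimes d\log v\Big].
\]
Here $\tau$ and $\kappa$ are constants, and $G$ is a weighted Fisher metric on $Z$. A measurable Riemannian metric $g$ on $Z$ is \emph{admissible} if it is uniformly equivalent to $g_X$ and $g\geq G$ almost everywhere.

Now let the input $x$ be random too, with law $w\ll m$. We write $I$ for mutual information and $h$ for differential entropy, and set
\[
h_g(x\,|\,p):=-\int\log\frac{dw}{d\vol_g}\,dw-I(x;p).
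\]
This is the average entropy, relative to $\vol_g$, of the conditional law of $x$ given $p$. We use three standard facts: it is concave in $w$; a further observation $y$ lowers it by $I(x;y\,|\,p)\geq0$; and $I(x;p)$ is weakly continuous on the set of all probability measures on $Z$, by (2) and dominated convergence.

\begin{definition}
The \emph{entropy} of a channel $v$ with an admissible metric $g$ is
\[
\cE(v,g):=\sup_w h_g(x\,|\,p)-n\kappa.
\]
\end{definition}

In $\R^n$, if $p-x$ is Gaussian with covariance $c^{-1}\mathrm{Id}$, then $G$ is the Euclidean metric and the entropy tends to $0$ as $Z$ exhausts $\R^n$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:finite}
Let $g$ be admissible for $v$, and let $\eps>0$. Every finite Borel partition of $\Omega$ has a finite refinement with the following property. Reporting only the cell that contains $p$ defines, with suitable precisions, a finite channel $v'$ for which $g$ is admissible, $\tau'\leq\tau$, and $\cE(v',g)\leq\cE(v,g)+\eps$.
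\end{lemma}

\section{Step 1: an entropy deficit from the volumes of balls}\label{sec:step1}

This is the only step in which scalar curvature appears. We observe a point through a Gaussian kernel of random width. The law of the width is chosen so that the error terms add up to a total derivative, which is why a lower limit suffices in the definition of $\Sc$.

\begin{theorem}\label{thm:deficit}
Let $Z\subset X$ be compact and $\rho\in(0,1)$. For all small $T>0$ there is a channel $v^T$ on $Z$ with $\tau\leq T$, whose outputs are pairs $(t,p)\in\R\times X$ with $d(x,p)\leq\rho$, and there is an admissible metric $g^T\geq g_X/e$, such that $A:=\limsup_{T\searrow0}\cE(v^T,g^T)/T$ satisfies:
\begin{enumerate}
\item[(a)] $A\leq-\sigma/3$, if $\Sc\geq\sigma>0$ almost everywhere;
\item[(b)] $A<0$, if $Z=X$ and $\Sc$ is as in Theorem \ref{thm:main}.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (b) put $\sigma=1$. All estimates take place in the $3$-neighborhood of $Z$, for $0<t\leq T$, with constants independent of $t$ and $T$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ near $0$ and vanishing on $[\rho,\infty)$. Writing $d=d(x,p)$, define
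\begin{gather*}
k_t(x,p)=(4\pi t)^{-n/2}e^{-d^2/4t}\chi(d)^2,\qquad\theta_t(x)=\int k_t(x,p)\,dm(p),\qquad \delta_t=-\log\theta_t,\\
v_t(x,p)=\frac{k_t(x,p)}{\theta_t(x)},\qquad M_t(x)=\int\frac{d^2}{2nt}\,v_t(x,p)\,dm(p).
\end{gather*}
Up to an exponentially small error, $\theta_t(x)$ is the integral over $r<\rho$ of $m(B(x,r))/\omega_nr^n$ against the probability measure on $(0,\infty)$ proportional to $r^{n+1}e^{-r^2/4t}dr$. This measure has second moment $2(n+2)t$. Hence (F1) and Fatou's lemma give
\begin{equation}\label{eq:delta}
-C_1T\leq\delta_t\leq\delta_T+C_1T\leq C,\qquad M_t\leq C,\qquad\liminf_{T\searrow0}\frac{\delta_T}{T}\geq\frac{\Sc}{3},
\end{equation}
and $\theta_t\to1$ almost everywhere. Differentiating $\theta_t$ gives $n(M_t-1)=-2t\,\partial_t\delta_t$.

The channel first chooses $t\in[T^5,T]$ with density proportional to $t^{-1/2}$, and then chooses $p$ with density $v_t(x,\cdot)$. Its precision is $c=1/(2t)$, so $\tau\leq T$ for small $T$. Write $\E_t$ for the average over $t$. Since $\delta_t+2t\partial_t\delta_t=2\sqrt t\,\partial_t(\sqrt t\,\delta_t)$, we have
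\begin{equation}\label{eq:telescope}
\E_t\big[n(M_t-1)-\delta_t\big]=-\delta_T+O(T^2).
\end{equation}

The Fisher metric of $v_t$ is the covariance of $d_x\log k_t$, and distance functions are $1$-Lipschitz. Thus $\tr_{g_X}G\leq n\E_tM_t+CT^2$; the terms involving $\chi'$ are exponentially small. Obtain $g=g^T$ from $G$ by replacing each eigenvalue $\lambda$, relative to $g_X$, with $\max(\lambda,1/e)$. As $\log\max(\lambda,1/e)\leq\lambda-1$ for $\lambda\geq0$,
\begin{equation}\label{eq:volg}
\log\frac{d\vol_g}{dm}\leq\frac n2\,\E_t(M_t-1)+CT^2.
\end{equation}

Let $w$ be a probability density on $Z$ with finite entropy $h(w)=-\int w\log w\,dm$, and let $w_t(p)=\int v_t(x,p)w(x)\,dm(x)$. Then
\begin{align*}
I(x;t,p)&=\E_t\Big[h(w_t)-\int h(v_t(x,\cdot))\,w\,dm\Big],\\
h(v_t(x,\cdot))&=\frac n2M_t+\frac n2\log4\pi t-\delta_t+O(T^2),
\end{align*}
and $\kappa=\frac12\E_t\log4\pi et$. Combining these with \eqref{eq:telescope} and \eqref{eq:volg} yields
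\begin{equation}\label{eq:first}
h_g(x\,|\,t,p)-n\kappa\leq-\int\delta_Tw\,dm+\E_t\big[h(w)-h(w_t)\big]+CT^2.
\end{equation}

Put $a=\sqrt{w/\theta_t}$ and $b=\sqrt{w_t/\theta_t}$. By the symmetry of $k_t$, both $a(x)^2k_t(x,p)$ and $b(p)^2k_t(x,p)$ are probability densities on $X\times X$. Let $D_t$ be the relative entropy of the first with respect to the second. Expanding the logarithm, and using that relative entropy dominates the squared Hellinger distance, we find
\begin{equation}\label{eq:D}
h(w)-h(w_t)=-D_t+\int\delta_t(w-w_t)\,dm,\qquad\iint(a(x)-b(p))^2k_t(x,p)\leq D_t.
\end{equation}

\begin{claim}
We have
\begin{equation}\label{eq:second}
h_g(x\,|\,t,p)-n\kappa\leq-\int\min\Big(\delta_T,\frac{\sigma T}3\Big)w\,dm-\frac12\E_tD_t+CT^2.
\end{equation}
\end{claim}
\begin{proof}[Proof of Claim]
Square the inequality
\[
|a(x)-b(x)|\leq|a(x)-b(p)|+|b(p)-a(x')|+|a(x')-b(x)|,
\]
average over $p,x'\in B(x,\sqrt t)$, and integrate in $x$. On each of the three pairs of points $k_t\geq C^{-1}t^{-n/2}$, so (F1) and \eqref{eq:D} give $\|a-b\|_{L^2}^2\leq CD_t$. Hence $\|w-w_t\|_{L^1}\leq C\sqrt{D_t}$.

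Let $\delta_t'=\min(\delta_t,\sigma T/3+C_1T)$. By \eqref{eq:delta}, $|\delta'_t|\leq CT$ and $0\leq\delta_t-\delta_t'\leq(\delta_T-\sigma T/3)_+$. Therefore
\[
\int\delta_t(w-w_t)\,dm\leq CT\sqrt{D_t}+\int\Big(\delta_T-\frac{\sigma T}3\Big)_+w\,dm.
\]
Insert this in \eqref{eq:D} and \eqref{eq:first}, and use $CT\sqrt{D_t}\leq\frac12D_t+C'T^2$.
\end{proof}

It remains to show that $w$ cannot concentrate where $\delta_T$ is small. We may assume $A>-\infty$. Choose $T_j\to0$ and densities $w^j$ for which the left side of \eqref{eq:second}, divided by $T_j$, tends to $A$. Then $\E_tD_t\leq CT_j$. The interval $[T_j/4,T_j]$ has probability at least $1/2$, so it contains some $t_j$ with $D_{t_j}\leq2\E_tD_t$. Let $a_j,b_j$ be the corresponding functions, and set
\[
u_j(x)=\int v_{t_j}(x,p)b_j(p)\,dm(p).
\]
We have $\int v_t\,dm(p)=1$ and $\int(\lip_xv_t)^2/v_t\,dm(p)\leq C/t$. Subtracting the number $a_j(x)$ from $b_j$ and applying the Cauchy -- Schwarz inequality gives
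\[
|u_j(x)-a_j(x)|^2+t_j(\lip u_j(x))^2\leq C\int(b_j(p)-a_j(x))^2k_{t_j}(x,p)\,dm(p).
\]
The integral of the right side is at most $CD_{t_j}\leq CT_j$. By (F2), after passing to a subsequence, $u_j$ and $a_j$ converge in $L^2$ to some $u$. Then $w^j=\theta_{t_j}a_j^2\to u^2$ in $L^1$, so $\int u^2=1$. By \eqref{eq:second}, \eqref{eq:delta} and Fatou's lemma,
\[
A\leq-\frac13\int\min(\Sc,\sigma)\,u^2\,dm-C^{-1}\liminf_{j\to\infty}\int(\lip u_j)^2\,dm.
\]
This proves (a). In case (b) both terms are nonpositive. If the second vanishes, then $u$ is constant by (F2), and the first is negative.
\end{proof}

\section{Step 2: lowering the rank of a map}\label{sec:step2}

Throughout this section $Z$ is as in Section \ref{sec:prelim}, $v$ is a finite channel on $Z$ with admissible metric $g$, and $\Psi:Z\to\R^N$ is a Lipschitz map whose differential has operator norm at most $\ell>0$ with respect to $g$. For $r>0$ put
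\[
\cL:=\frac{\pi^2(n+1)^2\ell^2\tau}{2r^2}.
\]
Given $\Lambda>0$, let $\xi$ denote a random vector in $\R^N$ which, conditionally on the input and on $p$, is a centered Gaussian with covariance $(c_p\Lambda^2)^{-1}\mathrm{Id}$. For a Lipschitz map $F:Z\to\R^N$, let $v^{F,\Lambda}$ be the channel with output $(p,y)$, where $y=F(x)+\xi$, and with precision $c_p$. It has the same $\tau$ and $\kappa$ as $v$, and its Fisher metric is $G+\Lambda^2dF^\top dF$. So the graph metric
\[
g^{F,\Lambda}:=g+\Lambda^2dF^\top dF
\]
is admissible for it.

\begin{lemma}\label{lem:graph}
For every $\eps>0$ there is $C$ such that, for every $\Lambda\geq N/\ell$, there is a $C$-Lipschitz map $F:Z\to\R^N$ with $|F-\Psi|<r$ and
\[
\cE(v^{F,\Lambda},g^{F,\Lambda})\leq\cE(v,g)+\cL+3\eps.
\]
\end{lemma}

\begin{proof}
Choose $R$ so that, for every $p$,
\[
\mathcal Z_p:=\int_{|z|<R}e^{-c_p|z|^2/2}dz\geq e^{-\eps}(2\pi/c_p)^{N/2}.
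\]
Note that $R$ does not depend on $\Lambda$. Let $\mathcal C$ be the convex set of families $\varphi=(\varphi_p)_{p\in\Omega}$ of convex $R$-Lipschitz functions on $\R^N$ whose pointwise Hessians $D^2\varphi_p$ are positive definite almost everywhere. Taking expectations in $\xi$ with $p$ fixed, define
\[
\beta_p(s)=\E\,\nabla\varphi_p(s+\xi),\qquad J_p(\varphi,s)=\log\det D\beta_p(s)-\frac{c_p}2\,\E|\nabla\varphi_p(s+\xi)|^2+\frac N2.
\]
The map $\beta_p$ is the gradient of a smooth convex function, $|\beta_p|\leq R$, and $D\beta_p(s)\geq\E D^2\varphi_p(s+\xi)>0$. The function $J_p$ is continuous in $s$ and concave in $\varphi$.

Fix a closed ball $B\subset\R^N$ containing the $r$-neighborhood of $\Psi(Z)$, and let $\mathcal N$ be the compact space of probability measures on $\Omega\times B$. If $(p,s)$ has law $\nu\in\mathcal N$ and $y=s+\xi$, put
\[
I(\nu):=I(s;y\,|\,p)=h(y\,|\,p)-h(\xi\,|\,p).
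\]
This is a continuous function of $\nu$.

\begin{claim}\label{cl:transport}
There are $\varphi^1,\dots,\varphi^q\in\mathcal C$ and a continuous map $\mathbf a$ from $\mathcal N$ to the standard simplex $\Delta\subset\R^q$ such that, writing $\varphi^a=\sum_ja_j\varphi^j$,
\begin{equation}\label{eq:transport}
\int J_p(\varphi^{\mathbf a(\nu)},s)\,d\nu\geq N\log\Lambda-I(\nu)-2\eps\qquad\text{for all }\nu\in\mathcal N.
\end{equation}
\end{claim}
\begin{proof}[Proof of Claim]
Fix $\nu$, and let $\varrho_p$ be the density of $y$ given $p$ (any Gaussian density if $p$ has probability zero). By the theorems of Brenier \cite{Br} and McCann \cite[Theorem 4.4]{Mc}, there is a convex function $\varphi_p$ whose gradient pushes $\varrho_p$ forward to $\mathcal Z_p^{-1}e^{-c_p|z|^2/2}\mathbf 1_{|z|<R}$, and the Monge -- Amp\`ere equation
\[
\log\det D^2\varphi_p-\frac{c_p}2|\nabla\varphi_p|^2=\log\varrho_p+\log\mathcal Z_p
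\]
holds almost everywhere. Since $\varrho_p>0$ everywhere, $\varphi\in\mathcal C$. By the concavity of $\log\det$,
\[
\int J_p(\varphi,s)\,d\nu\geq-h(y\,|\,p)+\frac N2\int\log\frac{2\pi e}{c_p}\,d\nu-\eps=N\log\Lambda-I(\nu)-\eps.
\]
With $2\eps$ in place of $\eps$, the same $\varphi$ works on a neighborhood of $\nu$. Cover $\mathcal N$ by finitely many such neighborhoods, let $\mathbf a$ be a subordinate partition of unity, and use the concavity of $J_p$.
\end{proof}

We next associate a map $F$ to each $\varphi\in\mathcal C$. Put $\ell'=(n+1)\ell$ and $\mu=\pi/(2r)$, and for $|u|<r$ define
\[
H(u)=2\tau\mu\ell'\tan(\mu|u|)\frac u{|u|}.
\]
This is the gradient of the smooth, uniformly convex function $-2\tau\ell'\log\cos(\mu|u|)$, which tends to infinity as $|u|\to r$. In the operator norm $\|DH\|\leq2\tau\mu^2\ell'(1+\tan^2(\mu|u|))$, so
\begin{equation}\label{eq:barrier}
\ell'\|DH\|-\frac{|H|^2}{2\tau}\leq2\tau\mu^2\ell'^2=\cL.
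\end{equation}
By convexity, for each $x\in Z$ the equation
\begin{equation}\label{eq:implicit}
\sum_pv_p(x)\beta_p(s)+H(s-\Psi(x))=0
\end{equation}
has a unique solution $s=F(x)\in B(\Psi(x),r)$. By the implicit function theorem it is a smooth function of $(v(x),\Psi(x))$. When $\varphi=\varphi^a$, it is smooth jointly in $(a,v(x),\Psi(x))$.

Equation \eqref{eq:implicit} places $F-\Psi$ in the ball $\{|H|\leq R\}$, on which $m_0\leq DH\leq m_1$ for positive constants independent of $\varphi$ and $\Lambda$. Subtract the equations at $x$ and $x'$, pair with $F(x)-F(x')$, and use the monotonicity of the $\beta_p$. This gives
\[
m_0|F(x)-F(x')|\leq R\sum_p|v_p(x)-v_p(x')|+m_1|\Psi(x)-\Psi(x')|.
\]
So the Lipschitz constant of $F$ is bounded independently of $\varphi$ and $\Lambda$.

\begin{claim}\label{cl:jacobian}
The density $\mathcal W=d\vol_{g^{F,\Lambda}}/d\vol_g$ satisfies, almost everywhere,
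\begin{equation}\label{eq:jacobian}
\log\mathcal W(x)\leq N\log\Lambda-\sum_pv_p(x)J_p(\varphi,F(x))+\cL.
\end{equation}
\end{claim}
\begin{proof}[Proof of Claim]
Fix a point $x$ of differentiability and a $g$-orthonormal basis $e_1,\dots,e_n$ there. We may assume that $dv_p=0$ whenever $v_p(x)=0$. Evaluating at $s=F(x)$, put
\[
M_0=\sum_pv_pD\beta_p,\qquad L_0=\sum_p\beta_p\otimes dv_p,\qquad M=M_0+DH,\qquad L=L_0-DH\,d\Psi.
\]
Differentiating \eqref{eq:implicit} gives $dF=-M^{-1}L$. Form the $N\times(N+n)$ matrices $Q_0=(M_0/\Lambda,L_0)$ and $Q=(M/\Lambda,L)$. Since $M$ is symmetric,
\[
\mathcal W^2=\det(\mathrm{Id}_N+\Lambda^2M^{-1}LL^\top M^{-1})=\Lambda^{2N}\frac{\det QQ^\top}{(\det M)^2}.
\]
Let $\|\cdot\|_1$ be the sum of the singular values and $|\cdot|$ the Hilbert -- Schmidt norm. We have $Q-Q_0=DH\,(\mathrm{Id}/\Lambda,-d\Psi)$ and $N/\Lambda+n\ell\leq\ell'$. The inequalities $\log t\leq t-1$ and $t\leq(t^2+1)/2$ therefore give
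\[
\tfrac12\log\det QQ^\top\leq\|Q\|_1-N\leq\tfrac12(|Q_0|^2-N)+\ell'\|DH\|.
\]
Also $\log\det M\geq\log\det M_0\geq\sum_pv_p\log\det D\beta_p$. Hence
\begin{equation}\label{eq:W}
\log\mathcal W\leq N\log\Lambda-\sum_pv_p\log\det D\beta_p+\tfrac12(|Q_0|^2-N)+\ell'\|DH\|.
\end{equation}

To bound $|Q_0|$, take expectations over $(p,\xi)$ with $x$ fixed. Consider the random vectors
\[
U=\nabla\varphi_p(F(x)+\xi)\in\R^N,\qquad S=\Big(c_p\Lambda\xi,\ \frac{dv_p(e_1)}{v_p},\dots,\frac{dv_p(e_n)}{v_p}\Big)\in\R^{N+n}.
\]
Gaussian integration by parts gives $\E[US^\top]=Q_0$, and \eqref{eq:implicit} says that $\E U=-H$. Because the law of $c_p$ does not depend on $x$, we have $\E[S/c_p]=0$. Thus
\[
Q_0=\E\Big[\sqrt{c_p}\Big(U+\frac H{\tau c_p}\Big)\frac{S^\top}{\sqrt{c_p}}\Big].
\]
Since $g$ is admissible, $\E[SS^\top/c_p]=\operatorname{diag}(\mathrm{Id}_N,G)\leq\mathrm{Id}$. Bessel's inequality, applied to each row, now yields
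\[
|Q_0|^2\leq\E\Big[c_p\Big|U+\frac H{\tau c_p}\Big|^2\Big]=\E\big[c_p|U|^2\big]-\frac{|H|^2}\tau.
\]
Substitute this in \eqref{eq:W} and apply \eqref{eq:barrier}.
\end{proof}

Finally we choose $\varphi$ so that both claims apply to an almost maximizing input law. For $a\in\Delta$, let $F_a$ and $\mathcal W_a$ be associated to $\varphi^a$. For an input law $w$ of finite entropy, let $\nu_{a,w}\in\mathcal N$ be the law of $(p,F_a(x))$. Then
\begin{equation}\label{eq:chain}
\mathcal Q(a,w):=h_{g^{F_a,\Lambda}}(x\,|\,p,y)=h_g(x\,|\,p)+\int\log\mathcal W_a\,dw-I(\nu_{a,w}).
\end{equation}
This is bounded above and concave in $w$. It is continuous in $a$ uniformly in $w$, because $F_a$ and $\log\mathcal W_a$ depend continuously on $a$ in $L^\infty$. So each point of $\Delta$ has a neighborhood on which a single $w$ maximizes $\mathcal Q(a,\cdot)$ up to $\eps$. By a finite partition of unity and concavity, we obtain a continuous family $w(a)$ with
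\[
\mathcal Q(a,w(a))\geq\sup_w\mathcal Q(a,w)-\eps.
\]
Brouwer's theorem gives $a\in\Delta$ with $a=\mathbf a(\nu_{a,w(a)})$. For this $a$, integrate \eqref{eq:jacobian} against $w(a)$ and apply \eqref{eq:transport} to get
\[
\int\log\mathcal W_a\,dw(a)\leq I(\nu_{a,w(a)})+\cL+2\eps.
\]
By \eqref{eq:chain}, the map $F=F_a$ has the required properties.
\end{proof}

\begin{theorem}\label{thm:rank}
If $\cE(v,g)+\cL<0$, then there is a Lipschitz map $F:Z\to\R^N$ with $|F-\Psi|\leq r$ whose differential has rank less than $n$ almost everywhere in the interior of $Z$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:graph} and the Arzel\`a -- Ascoli theorem, there are $\delta>0$, a sequence $\Lambda\to\infty$, and maps $F_\Lambda$ converging uniformly to a Lipschitz map $F$ with $|F-\Psi|\leq r$, such that the associated channels $v_\Lambda$ and metrics $g_\Lambda$ satisfy
\begin{equation}\label{eq:negative}
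\cE(v_\Lambda,g_\Lambda)\leq-2\delta.
\end{equation}
Suppose that $dF$ has rank $n$ on a subset of positive measure of the interior of $Z$. Then $N\geq n$.

First let $N=n$. Take an interior point $x_0$ and a number $a$ as in Lemma \ref{lem:stable}. Fix $\rho$ so small that the lemma applies and that $I(x;p)\leq\delta$ for every input law supported in $B(x_0,\rho)$. For large $\Lambda$, the set $F_\Lambda(B(x_0,\rho))$ contains a ball $D$ of radius $a\rho$. Let $w$ be the normalized restriction of $\vol_{g_\Lambda}$ to $B(x_0,\rho)\cap F_\Lambda^{-1}(D)$. By the area formula, this set has $g_\Lambda$-volume at least $\Lambda^n|D|$.

Under $w$ we have $F_\Lambda(x)\in D$. Comparing the law of $y$ with the density proportional to $\exp(-\sqrt\Lambda\operatorname{dist}(y,D))$ shows that $h(y\,|\,p)\leq\log|D|+o(1)$. Also $h(\xi\,|\,p)=n\kappa-n\log\Lambda$. Therefore
\begin{align*}
h_{g_\Lambda}(x\,|\,p,y)&\geq\log(\Lambda^n|D|)-I(x;p)-h(y\,|\,p)+h(\xi\,|\,p)\\
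&\geq n\kappa-\delta-o(1).
\end{align*}
This contradicts \eqref{eq:negative}, and proves the theorem when $N=n$.

For general $N$, there is a coordinate projection $\Pi:\R^N\to\R^n$ such that $\Pi F$ has rank $n$ on a subset of positive measure of the interior. By Lemma \ref{lem:finite} we may replace $v_\Lambda$ by a finite channel of entropy at most $-\delta$, without increasing $\tau$. The differential of $\Pi F_\Lambda$ has norm at most $1/\Lambda$ with respect to $g_\Lambda$. So the case already proved gives Lipschitz maps $F_\Lambda':Z\to\R^n$, of rank less than $n$ almost everywhere in the interior, with $|F'_\Lambda-\Pi F_\Lambda|\leq C/\Lambda$. These converge uniformly to $\Pi F$ and send the interior of $Z$ to null sets, contradicting Lemma \ref{lem:stable}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:width}]
Apply Theorem \ref{thm:deficit}(a) and Lemma \ref{lem:finite} to a compact neighborhood of $Z$. For small $T$ we obtain a finite channel with $\tau\leq T$ and an admissible metric $g\geq g_X/e$ such that $\cE\leq-0.3\,\sigma T$. We may take $\ell=\sqrt e$. With $r=7(n+1)/\sqrt\sigma$,
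\[
\cL\leq\frac{\pi^2e}{98}\,\sigma T<0.28\,\sigma T.
\]
Theorem \ref{thm:rank} and the area formula finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
Apply Theorem \ref{thm:deficit}(b) with radius $\rho/8$, and then Lemma \ref{lem:finite} with cells of diameter at most $\rho/8$. This gives a finite channel $v$ on $X$ and an admissible $g\geq g_X/e$ with $\cE(v,g)<0$, such that each $v_p$ has support of diameter less than $\rho/2$. Choose $r$ so that $\cE(v,g)+\cL<0$ when $\ell=\sqrt e$.

Let $Z'$ be a small compact neighborhood of $Z$. Two points of $Z'\cap P^{-1}(\operatorname{supp}v_p)$ at distance less than $\rho$ are at distance less than $\rho/2$. So this set splits into finitely many $\rho$-separated pieces, on each of which $P$ preserves distances. Define a channel on $Z'$ whose output $\tilde p$ consists of $p$, chosen with probability $v_p(P(z))$, together with the piece that contains the input $z$. It has the same $\tau$ and $\kappa$, and $P^*g$ is admissible for it. Given $\tilde p$, the point $z$ is determined by $P(z)$, so
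\[
h_{P^*g}(z\,|\,\tilde p)=h_g(P(z)\,|\,\tilde p)\leq h_g(P(z)\,|\,p).
\]
The new entropy is thus at most $\cE(v,g)$. Now apply Theorem \ref{thm:rank} on $Z'$, and the area formula.
\end{proof}

\section{Step 3: nonpositively curved targets}\label{sec:step3}

Nonpositive curvature allows us to shrink $f$ towards any point of $Y$. We do this for all points at once, using an open subset of a Euclidean space as the parameter space. Since the parameter space is flat, the singularities of $Y$ cost no scalar curvature.

Let $X$, $Y$ and $f$ be as in Theorem \ref{thm:main}. Barycenters in $\CAT(0)$ spaces depend on the weights in a Lipschitz way \cite{St}, so a fine Lipschitz partition of unity lets us assume that $f$ is Lipschitz. Given an open set $U\subset\R^k$ and a locally Lipschitz map $\beta:U\to Y$, let
\[
W=\{(x,u,\gamma): x\in X,\ u\in U,\ \gamma:[0,1]\to Y\text{ a local geodesic from }\beta(u)\text{ to }f(x)\}.
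\]
Each homotopy class of paths in $Y$ contains exactly one local geodesic, so $W$ is a covering space of $X\times U$. The projection $\pr:W\to X$ is a fiber bundle whose fibers are oriented $k$-manifolds. We write $|\gamma|$ for the length of $\gamma$.

\begin{lemma}\label{lem:family}
There is $k=k(Y)$ such that, for every $\eps>0$, there are $U\subset\R^k$ and $\beta$ as above, a compact set $Z\subset W$, and a locally Lipschitz map $V:W\to\R^k$ such that:
\begin{enumerate}
\item $V$ is locally $\eps$-Lipschitz in $x$ when $u$ is fixed;
\item $|V|\geq1$ on $\partial Z$;
\item for each $x$, the restriction of $V$ to $\pr^{-1}(x)\cap\operatorname{int}Z$ has degree $(-1)^k$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $Y$ be compact. Choose $\rho_0>0$ so that the universal covering map preserves distances on balls of radius $2\rho_0$. Take a finite cover of $Y$ by $k$ balls of radius $\rho_0/10$. A subordinate Lipschitz partition of unity is a map $\alpha$ from $Y$ to the nerve of the cover, which lies in $\R^k$. Let $U$ be a connected open neighborhood of the nerve that admits a Lipschitz retraction onto it. Let $\beta$ be this retraction, followed by the barycenter of the centers of the balls. Then $d(\beta\alpha(y),y)\leq\rho_0/10$, and in particular $\beta\alpha$ is homotopic to the identity.

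Choose $\eta>0$ so that the closed $\eta$-neighborhood $U_0$ of $\alpha(Y)$ lies in $U$, and so that $|u-\alpha(y)|\leq\eta$ implies $d(\beta(u),y)<\rho_0$. For $s\in(0,1]$ set
\[
Z_s=\{u\in U_0,\ s|\gamma|\leq\rho_0\},\qquad V_s(x,u,\gamma)=\frac{\alpha(\gamma(s))-u}\eta.
\]
The set $Z_s$ is compact. On its boundary either $u\in\partial U_0$ or $d(\beta(u),\gamma(s))=\rho_0$, and in both cases $|V_s|\geq1$. Hence the degree in (3) does not depend on $s$. For $s=1$, the only zero over $x$ has $u=\alpha f(x)$ and $\gamma$ minimizing, and its index is $(-1)^k$. By the convexity of the distance function in a $\CAT(0)$ space, $V_s$ is locally Lipschitz in $x$ with constant $s\operatorname{Lip}(f)\operatorname{Lip}(\alpha)/\eta$. It suffices to take $s$ small.

Now let $Y$ be a complete manifold. Embed it isometrically in some $\R^k$ by Nash's theorem, and choose $s>0$ with $s\operatorname{Lip}(f)\leq\eps$. Let $Y_0$ be the closed $(1/s)$-neighborhood of $f(X)$. Let $U$ be a tubular neighborhood of a precompact open subset of $Y$ containing $Y_0$, with projection $\beta$. For small $\eta>0$ set
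\[
Z=\{\beta(u)\in Y_0,\ |u-\beta(u)|\leq\eta,\ s|\gamma|\leq1\},\qquad V=s\dot\gamma(0)+\frac{\beta(u)-u}\eta.
\]
Property (1) holds because the inverse of the exponential map of the universal cover is $1$-Lipschitz. Property (2) holds because the two terms of $V$ are orthogonal. The only zero over $x$ has $u=f(x)$ and $\gamma$ constant, and there $\partial_uV$ is negative definite, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be as in Lemma \ref{lem:family}, and let $\mathbb T^k=\R^k/\mathbb Z^k$. Choose $\rho<1/10$ so that the pullback by $f$ of the universal cover of $Y$ is trivial over every ball of radius $4\rho$ in $X$. By \eqref{eq:product}, Theorem \ref{thm:cover} applies to $X\times\mathbb T^k$, in dimension $n+k$; let $r=r(X\times\mathbb T^k,\rho)$. Now take $U,\beta,Z,V$ from Lemma \ref{lem:family} with $\eps<1/(6r)$.

For $\lambda>0$, give $W$ the length metric lifted from $X\times\lambda U$, truncated at $1$. The map $P(x,u,\gamma)=(x,\lambda u\bmod\mathbb Z^k)$ is a local isometry. For large $\lambda$ it preserves distances on the $\rho$-balls centered near $Z$, and the map $(\lambda u,V/\eps)$ is locally $3$-Lipschitz near $Z$. Theorem \ref{thm:cover} therefore gives a Lipschitz map $(u',V'):Z\to\R^k\times\R^k$ whose image is $\cH^{n+k}$-null, with
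\[
|u'-u|\leq3r/\lambda,\qquad|V'-V|\leq3r\eps<1/2.
\]
We take $\lambda$ so large that the segments from $u$ to $u'$ lie in $U$. By Eilenberg's inequality \cite[2.10.25]{Fe}, there is $b\in\R^k$ with $|b|<1/2$ such that the compact set $\Sigma=\{V'=b\}$ satisfies $\cH^n(u'(\Sigma))=0$. By Lemma \ref{lem:family}(2), $\Sigma\subset\operatorname{int}Z$.

In what follows, cohomology means sheaf cohomology, which agrees with \v Cech cohomology on these spaces.

\begin{claim}
For every local system $\mathcal A$ on $Y$ and every $\zeta\in H^n(Y;\mathcal A)$, we have $f^*\zeta=0$.
\end{claim}
\begin{proof}[Proof of Claim]
On $\Sigma$, the map $f\circ\pr$ is homotopic to $\beta\circ u$ along the paths $\gamma$, and hence to $\beta\circ u'$. Triangulate $U$ linearly. A compact $\cH^n$-null set misses an interior point of each simplex of dimension at least $n$, and it remains null after radial projection from such points. So $u'|_\Sigma$ can be deformed into the $(n-1)$-skeleton of $U$. It follows that $\pr^*f^*\zeta$ vanishes on $\Sigma$, and therefore on some open neighborhood $O\subset\operatorname{int}Z$ of $\Sigma$.

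Pull back the generator of $H^k(\R^k,\R^k\setminus\{b\})$ by $V'$ to get a compactly supported class $\vartheta\in H_c^k(O;\mathbb Z)$. Its integral over each fiber of $\pr|_O$ is the degree of $V'$ at $b$. This equals $(-1)^k$ by Lemma \ref{lem:family}, since $|V'-b-V|<1$. Integration along the fibers and the projection formula (see \cite[Chapters II and III]{KS}) give
\[
(-1)^kf^*\zeta=\pr_!\big(\pr^*f^*\zeta\smile\vartheta\big)=0.\qedhere
\]
\end{proof}

There are a connected simplicial complex $Y'$, a map $\alpha:Y\to Y'$, and a locally Lipschitz map $\beta':Y'\to Y$ with $\beta'\alpha$ homotopic to the identity. Indeed, in the compact case take $Y'=U$ and the maps in the proof of Lemma \ref{lem:family}, and in the Riemannian case take a smooth triangulation of $Y$. Let $Y''$ be the $(n-1)$-skeleton of $Y'$.

Since $n\geq3$, obstruction theory provides a class $o\in H^n(Y';\pi_n(Y',Y''))$ such that a map from an $n$-dimensional complex to $Y'$ can be deformed into $Y''$ exactly when it pulls $o$ back to zero. The same holds for maps from $X$. Indeed, $X$ has covering dimension at most $n$ because $\cH^{n+1}(X)=0$, so it is an inverse limit of finite complexes of dimension at most $n$; the map factors up to homotopy through one of them, and \v Cech cohomology is continuous under inverse limits.

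By the claim, $f^*\alpha^*o=0$. So $\alpha f$ is homotopic to a map into a finite subcomplex of $Y''$. Composing with $\beta'$ proves the theorem.
\end{proof}

\appendix
\section{Reduction to finite channels}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:finite}]
Round $c$ up to a function $c'$ of $c$ that takes finitely many values and satisfies $c\leq c'\leq e^{\eps/n}c$. The law of $c'$ does not depend on $x$, and we have $\tau'\leq\tau$ and $n\kappa'\geq n\kappa-\eps/2$.

Take an increasing sequence of finite Borel partitions $\mathcal P_j$ of $\Omega$ that generates the Borel sets, and refines both the given partition and the level sets of $c'$. For $A\in\mathcal P_j$ the function $v_A(x)=\int_Av(x,p)\,dp$ is Lipschitz, and by the Cauchy -- Schwarz inequality
\[
\frac{dv_A\otimes dv_A}{c'_Av_A}\leq\int_A\frac{dv\otimes dv}{c\,v}\,dp
\]
almost everywhere on $\{v_A>0\}$. So $g$ is admissible for each of these finite channels.

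Let $I_j(w)$ be the mutual information between the input and the cell of $\mathcal P_j$ that contains $p$. By martingale convergence, $I_j(w)$ increases to $I(x;p)$ for every probability measure $w$ on $Z$. These functions and their limit are continuous on the weakly compact set of all such $w$. By Dini's theorem the convergence is uniform, and we choose $j$ for which the difference is at most $\eps/2$.
\end{proof}

\end{document}
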